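\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\OO}{{\rm O}}
\newcommand{\Ot}{\widetilde{\rm O}}
\newcommand{\dd}{\partial\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
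\newcommand{\hb}{\hat b}
\newcommand{\rin}{{\rm in}}
\newcommand{\rout}{{\rm out}}

\title{\textbf{Partition function of 2D Coulomb gases with\\ general potentials and hard walls}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain the large $N$ expansion, through the constant term, of the partition function of the two-dimensional Coulomb gas at $\beta=2$, without any symmetry assumption. The droplet may be any connected set bounded by analytic curves. Each curve may be a soft edge, a hard wall at the natural edge of the droplet, or a hard wall carrying a surface charge. The coefficient of $\log N$ is $-\chi/12$, where $\chi$ is the Euler characteristic, corrected by $+1/4$ for each charged inner wall and by $-1/4$ for a charged outer wall. The constant term is given explicitly through conformal maps. This extends the radially symmetric result of Allard, Forrester, Lahiry and Shen. For these droplets it proves the conjectures of Jancovici--Manificat--Pisani and of Zabrodin--Wiegmann at $\beta=2$. It also gives the Ginibre hole probability of any analytic Jordan domain in the bulk, with relative error tending to zero.
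\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Plasmas, droplets and walls}
At inverse temperature $\beta=2$, the partition function of $N$ logarithmically interacting charges in an external potential $NQ$ is
\begin{equation}\label{ZN}
Z_N=\frac1{N!}\int_{\C^N}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^Ne^{-NQ(z_j)}\,dA(z_j),\qquad dA=\frac{d^2z}{\pi}.
\end{equation}
A hard wall is imposed by setting $Q=+\infty$ on one side of a curve. For large $N$ the charges fill a compact set $S$, the droplet. The plasma in a disk was solved by Alastuey and Jancovici \cite{AJ}. For regular potentials, $\log Z_N$ is known up to order $N$ at every temperature \cite{LS}.

Two conjectures concern the later terms. Jancovici, Manificat and Pisani \cite{JMP} predicted that the free energy $-\log Z_N$ of a neutral plasma contains the term $\frac{\chi}{12}\log N$, with $\chi$ the Euler characteristic of $S$. Zabrodin and Wiegmann \cite{ZW} predicted that, without walls, the constant term of $\log Z_N$ contains $-\frac12\log\det$ of the Laplacian on $\C\setminus S$. A further constant $\chi\zeta'(-1)$ was proposed in \cite{BKS}. We refer to \cite[\S1]{BYY} for the current formulation.

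Without walls, these predictions are proved for radial potentials \cite{BKS,ACC} and for quadratic potentials with one point charge \cite{BSY,BYY}. Rougerie \cite{Rou} showed, for a flat droplet with small well separated holes, that the holes contribute additively, without obtaining the expansion itself. The analogue on closed surfaces is also known \cite{Kle,KMMW}.

With a wall, Allard, Forrester, Lahiry and Shen \cite{AFLS} found the expansion up to ${\rm o}(1)$ for a radial potential and a concentric circular wall, following Charlier's work on annular gaps \cite{Ch1}. They observed that the coefficient of $\log N$ drops by $\frac14$ when the wall is pushed into the droplet, and left the explanation open. The cylinder is treated in \cite{SF}, and the case $Q=0$ on a Jordan domain in \cite{JV}. For a wall of general shape cutting a droplet, only the leading order appears to be known \cite{AR,Ch2}.

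In this paper we remove the radial symmetry, from both the potential and the walls, and allow any number of boundary curves. Soft edges and walls are covered by a single formula.

\subsection{Description of the model}\label{S1.2}
Let $Q:\C\to(-\infty,+\infty]$ be lower semicontinuous, with $Q(z)\ge(2+c)\log|z|$ near infinity for some $c>0$. The equilibrium measure $\mu$ is the probability measure minimising
\[
\iint\log\frac1{|z-w|}\,d\mu(z)\,d\mu(w)+\int Q\,d\mu .
\]
We write $I$ for the minimum and $S$ for the support of $\mu$. For a suitable constant $\ell$, the function $\check Q(z)=2\int\log|z-w|\,d\mu(w)+\ell$ satisfies $\check Q\le Q$, with equality on $S$ in the regular situation considered here \cite{ST}.

\begin{assumptions}\label{ass}
\begin{enumerate}
\item The droplet $S$ is connected and is bounded by disjoint real-analytic Jordan curves $\Gamma_0,\dots,\Gamma_d$, with $\Gamma_0$ the outer one. Thus $\chi=1-d$. We denote by $G_i$ the component of $\hat\C\setminus S$ bounded by $\Gamma_i$.
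\item $Q|_S$ is $C^\infty$ up to the boundary, and $b:=\dd Q=\frac14\Delta Q>0$ on $S$. The boundary values of $Q|_S$ and of its gradient are real-analytic. Then $\mu=b\,1_S\,dA+\nu$, where $\nu=s\,|dz|/2\pi$ lives on $\partial S$ and $s\ge0$ is real-analytic.
\item Each $\Gamma_i$ is of one of three types.
\begin{itemize}
\item \emph{Soft edge}: $Q$ is $C^\infty$ near $\Gamma_i$, and $Q>\check Q$ in $G_i$. This forces $s=0$ on $\Gamma_i$.
\item \emph{Neutral wall}: $Q=+\infty$ in $G_i$, and $s=0$ on $\Gamma_i$.
\item \emph{Charged wall}: $Q=+\infty$ in $G_i$, and $s>0$ on $\Gamma_i$.
\end{itemize}
\end{enumerate}
\end{assumptions}

The analyticity in item 2 holds if $Q|_S$ is real-analytic near $\partial S$. It also holds for every smooth radial potential with concentric boundaries. We write $\eta=\nu(\partial S)$ for the total surface charge, $n$ for the outward normal of $S$, and $\kappa$ for the signed curvature, so that $\int_{\partial S}\kappa\,|dz|=2\pi\chi$.

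Let $f_i$ be a conformal map of $\{|w|>1\}\cup\{\infty\}$ onto $G_i$. For $i=0$ we require $f_0(\infty)=\infty$ and $c_0:=f_0'(\infty)>0$. Each $f_i$ continues across the unit circle. We use the coordinates $w=e^{i\theta-y}$, in which the droplet lies on the side $y\ge0$. On the unit circle we put
\begin{equation}\label{bdata}
\hb_i=(b\circ f_i)|f_i'|^2,\qquad \sigma_i=(s\circ f_i)|f_i'|,\qquad k_i=\big((\partial_n\log b+2\kappa)\circ f_i\big)|f_i'| .
\end{equation}
For a real function $u$ on the circle, $\av u$ is its mean and $u_j$ are its Fourier coefficients. The Fourier multiplier $|j|$ is denoted by $\Lambda$, and
\[
\cS(u)=\sum_{j\ge1}j|u_j|^2=\tfrac12\av{u\Lambda u}.
\]

We write $Z_n[U]$ for the integral \eqref{ZN} with $n$ particles and weight $e^{-U}$. If $P_j$ are the monic orthogonal polynomials of $e^{-U}dA$ and $h_j$ their squared norms, then
\begin{equation}\label{prod}
\log Z_n[U]=\sum_{j=0}^{n-1}\log h_j .
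\end{equation}
The symbol $\Ot(x)$ means $\OO(x\log^CN)$ for some constant $C$.

\section{Main results}
With $\Phi(x)=\log(\frac12\erfc x)$, we need four of the universal constants of \cite{AFLS}:
\begin{equation}\label{consts}
\begin{aligned}
\gamma^\rin&=-\frac1{\sqrt2}\int_{-\infty}^0\Phi\,dx,&
\gamma^\rout&=-\frac1{\sqrt2}\int_0^\infty\log\big(\sqrt\pi\,xe^{x^2}\erfc x\big)\,dx,\\
\beta^\rin&=-\frac16\int_{-\infty}^0(x^2+1)\Phi'\,dx,\quad&
\beta^\rout&=-\frac16\int_0^\infty\big[x(2x^2+3)+(x^2+1)\Phi'\big]dx .
\end{aligned}
\end{equation}
The geometry enters through the Liouville actions of the components of the complement. With $F_i(\zeta)=f_i(1/\zeta)$, these are
\[
\cD_0=\int_{|w|>1}\Big|\frac{f_0''}{f_0'}\Big|^2dA-4\log c_0,\qquad
\cD_i=\int_{\D}\Big|\frac{F_i''}{F_i'}\Big|^2dA+4\log|F_i'(0)|\quad(i\ge1).
\]
For a bounded domain $D$ and a real function $\lambda$ we also set
\begin{equation}\label{AD}
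A_D(\lambda)=\int_D|\partial\lambda|^2dA+\frac1\pi\int_{\partial D}\kappa\lambda\,|dz|,\qquad\text{and}\qquad
\cL_S=A_S(\log b)-\sum_{i=0}^d\cD_i .
\end{equation}
Finally, let $e_0=-1$ and $e_i=+1$ for $i\ge1$, and attach to each curve two numbers:
\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{l|c|l}
$\Gamma_i$&$\gamma_i$&$Y_i$\\\hline
soft&$0$&$\frac{e_i}4\av{\log\hb_i}+\frac18\cS(\log\hb_i)$\\
neutral&$\gamma^\rin$&$\frac{e_i}4\av{\log\hb_i}+\frac18\cS(\log\hb_i)+\beta^\rin\av{k_i}+\frac{e_i}2\log2$\\
charged&$\gamma^\rin+\gamma^\rout$&$\frac{e_i}2\av{\log\sigma_i}+\frac12\cS(\log\sigma_i)+\av{\hb_i/\sigma_i}+(\beta^\rin+\beta^\rout)\av{k_i}+\frac{e_i}4\log2\pi$
\end{tabular}
\end{center}

\subsection{General case}
\begin{theorem}\label{main}
Under Assumptions \ref{ass}, as $N\to\infty$,
\begin{equation}\label{mainformula}
\begin{aligned}
\log Z_N={}&-IN^2-\frac{1+\eta}2N\log N
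+\Big[\frac{1-\eta}2\log2\pi+\eta-\frac12\int_Sb\log b\,dA-\int\log s\,d\nu\Big]N\\
&-\frac{\sqrt N}\pi\sum_{i=0}^d\gamma_i\int_{\Gamma_i}\sqrt b\,|dz|
+\Big(-\frac\chi{12}+\frac14\sum_{\Gamma_i\ \rm charged}e_i\Big)\log N\\
&+\chi\zeta'(-1)+\frac{\cL_S}{12}-\frac1{32\pi}\int_{\partial S}\partial_n\log b\,|dz|+\sum_{i=0}^dY_i+\Ot(N^{-1/2}).
\end{aligned}
\end{equation}
\end{theorem}

\begin{example}
1.~Let $Q$ be radial, with a wall on the unit circle. The boundary data are constant, so all $\cS$ terms vanish. Moreover $\sigma_0=\eta$ and $k_0=2+\partial_r\log b(1)$. An inner soft edge of radius $r_0$ has $\cD_1=4\log r_0$. The partition function of \cite{AFLS} is $\pi^NZ_N$. After their constants $\alpha^{\rm in/out}$ are expressed through $\beta^{\rm in/out}$ as in \cite[\S2.4]{AFLS}, \eqref{mainformula} becomes their In/Out Annulus and In/Out Disk theorems, now with a rate of convergence.

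2.~The non-radial terms can be tested on $Q=(1-\eta)|z|^2-2t\re z$ in the unit disk, with $2|t|<\eta<1$. Here $\sigma_0=\eta+2t\cos\theta$. The coefficient of $t^2$ in the explicit terms of \eqref{mainformula} is
\[
N^2-N/\eta+1/\eta^2+2(1-\eta)/\eta^3 .
\]
The exact coefficient of $t^2$ in $\log Z_N$ is $N^2h_N/h_{N-1}$ at $t=0$. Expanding these two radial integrals gives the same four terms.

3.~The plasma of \cite{JMP} in a container $S$ has constant $b$, with $Q(z)=2b\int_S\log|z-w|\,dA(w)$ on $S$ and neutral walls on all of $\partial S$. For every connected container with analytic boundary, \eqref{mainformula} gives the predicted term $\frac\chi{12}\log N$ in the free energy.
\end{example}

\subsection{Soft case}
\begin{corollary}\label{soft}
Suppose that all the $\Gamma_i$ are soft. Let $\lambda=\log b$, and let $\lambda^H$ be the bounded harmonic extension of $\lambda|_{\partial S}$ to $\C\setminus S$. Then
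\begin{align*}
\log Z_N={}&-IN^2-\frac N2\log\frac N{2\pi}-\frac N2\int_Sb\log b\,dA-\frac\chi{12}\log N+\chi\zeta'(-1)+\frac1{24}\sum_{i=0}^d\cD_i\\
&+\frac1{12}\int_S|\partial\lambda|^2dA+\frac18\int_{\C\setminus S}|\partial\lambda^H|^2dA
-\int_{\partial S}\Big(\frac{\kappa\lambda}{24\pi}+\frac{\partial_n\lambda}{32\pi}\Big)|dz|+\Ot(N^{-1/2}).
\end{align*}
\end{corollary}
\begin{proof}
On the circle, $\log\hb_i=\lambda\circ f_i+u$ with $u=\log|f_i'|^2$. We have $\Lambda u=-2\kappa|f_i'|-2e_i$ and $\cS(u)+2e_i\av u=\cD_i$. Hence
$Y_i=\frac18\int_{G_i}|\partial\lambda^H|^2dA+\frac18\cD_i-\frac1{8\pi}\int_{\Gamma_i}\kappa\lambda\,|dz|$. Insert this in \eqref{mainformula}.
\end{proof}

By the Polyakov--Alvarez formula, $\frac1{24}\sum_i\cD_i$ is the term $-\frac12\log\det\Delta_{\C\setminus S}$ of \cite{ZW}, up to normalisation. For constant $b$, the corollary is the formula that \cite{BYY} proves for quadratic potentials with a point charge.

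\subsection{Hole probabilities}
\begin{corollary}\label{hole}
Let $\Omega$ be a Jordan domain with analytic boundary and $\overline\Omega\subset\D$. Let $\phi$ solve $\Delta\phi=-4$ in $\Omega$ with $\phi=0$ on $\partial\Omega$, and put $s=\frac12|\nabla\phi|$ and $\eta=|\Omega|/\pi$. Define $\sigma_1$ and $\cD_1$ as above with $G_1=\Omega$. The probability $\mathcal P_N$ that the Ginibre ensemble $(Q=|z|^2)$ has no point in $\Omega$ satisfies
\begin{align*}
\log\mathcal P_N={}&-\frac{N^2}2\int_\Omega\phi\,dA-\frac\eta2N\log(2\pi N)+\Big[\eta-\int_{\partial\Omega}s\log s\,\frac{|dz|}{2\pi}\Big]N
-\frac{\gamma^\rin+\gamma^\rout}\pi|\partial\Omega|\sqrt N\\
&+\frac13\log N-\frac{\cD_1}{12}+\frac{\av{\log\sigma_1}+\cS(\log\sigma_1)}2+\int_{\partial\Omega}\frac{|dz|}{2\pi s}\\
&-2(\beta^\rin+\beta^\rout)-\zeta'(-1)+\frac{\log2\pi}4+\Ot(N^{-1/2}).
\end{align*}
\end{corollary}
\begin{proof}
Setting $Q=+\infty$ on $\Omega$ replaces $\check Q$ by $\check Q+\phi1_\Omega$ and increases $I$ by $\frac12\int_\Omega\phi\,dA$. By Hopf's lemma, $\partial\Omega$ is a charged wall. Subtract the two instances of \eqref{mainformula}, using $\av{k_1}=-2$.
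\end{proof}

The same subtraction applies to any real-analytic potential satisfying Assumptions \ref{ass} and to $p$ such holes in the interior of $S$ with disjoint closures. The coefficient of $\log N$ is then $p/3$.

\subsection{Discussion}
The proof explains the coefficient of $\log N$ asked about in \cite{AFLS}. The quantity which behaves well under conformal maps is $Z_{N-1}[NQ]$. Its bulk contributes $\frac\chi6\log N$. Each soft edge or neutral wall adds $\frac14\log N$, and each charged wall adds $\frac12\log N$. Restoring the last particle multiplies by $h_{N-1}$. Apart from an exponential factor, this is the width of the layer at $\Gamma_0$ in which that particle lives: $N^{-1}$ at a charged wall and $N^{-1/2}$ otherwise. This is why the outer curve enters with the opposite sign.

The proof has three parts. Section \ref{S3} computes $h_n$ for $n$ near or above $N$. Section \ref{S5} sums these norms up to $n=\infty$ when $S$ is a disk, which reduces $Z_N$ to the full Bergman kernel of the disk. Section \ref{S6} transplants each $G_i$ to such a disk model, using the locality estimate of Section \ref{S4}. The radial theorems of \cite{AFLS,BKS} are not used.

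Several ideas come from earlier work. The trial polynomials of Section \ref{S3} are of the kind introduced by Hedenmalm and Wennman \cite{HW1}, and for a fixed weight, expansions like Lemma \ref{fixed} are in \cite{HW2,Hub}. Lemma \ref{loc} is an Agmon estimate in the style of \cite{Del}. Proposition \ref{sphere} follows Klevtsov \cite{Kle}. Comparison of an edge kernel with a translation invariant model is used at leading order in \cite{CW}. Additivity over holes was found in a special model in \cite{Rou}.

We do not treat $\beta\ne2$, non-analytic boundaries, or walls charged along only part of their length. Nor do we treat disconnected droplets, for which oscillatory terms occur \cite{ACC}, or the degenerate Out Annulus case of \cite{AFLS}, in which all the charge lies on the wall. The error term is not claimed to be sharp.

\section{Asymptotic expansion of the summands $\log h_n$}\label{S3}
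The function $\check Q|_{G_i}$ is harmonic and has analytic boundary values, so it continues to a harmonic function $V_i$ across $\Gamma_i$. For $y\le y_0$, with $y_0>0$ small, put
\begin{equation}\label{Rdef}
R_i=(Q-V_i)\circ f_i .
\end{equation}
We drop the index. We have $R=0$ at $y=0$, and $(\partial_\theta^2+\partial_y^2)R=4(b\circ f)|wf'|^2$. The jump of $\partial_n\check Q$ across the curve is $2s$. Therefore
\begin{equation}\label{jet}
R=2\sigma y+2\hb y^2+\OO(y^3),\qquad\text{and}\qquad R=2\hb y^2-\tfrac23\hb k\,y^3+\OO(y^4)\quad\text{if }\sigma\equiv0.
\end{equation}
We choose $y_0$ so that $\partial_y^2R\ge c>0$ on the interval $J$ below. In this section $N$ need not be an integer.

\subsection{One-dimensional integrals}
Define
\[
M(\theta,m)=2\int_Je^{-2my-NR(\theta,y)}dy,\qquad\varphi=\log M,
\]
and let $p(y)=2e^{-2my-NR}/M$ be the associated probability density on $J$. The interval $J$, the range of $m$, and the width $\varepsilon$ of $p$ are as follows, with $m^\pm=\max(\pm m,0)$:
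\begin{center}
\begin{tabular}{llll}
charged:&$J=[0,y_0]$,&$m\ge0$,&$\varepsilon=(N+m)^{-1}$;\\
neutral:&$J=[0,y_0]$,&$m\ge-2\sqrt N\log N$,&$\varepsilon=(\sqrt N+m^+)^{-1}$;\\
soft:&$J=[-y_0,y_0]$,&$-2\sqrt N\log N\le m\le1$,&$\varepsilon=(\sqrt N+m^+)^{-1}$.
\end{tabular}
\end{center}
The exponent $2my+NR$ has second derivative comparable to $N$, and its minimum on $J$ is within $\Ot(\varepsilon)$ of $0$. Its slope is at least $c/\varepsilon$ if the wall is charged or if $m\ge\sqrt N$. With (A3) of the Appendix, this gives
\begin{equation}\label{pfacts}
\E|y|^j=\Ot(\varepsilon^j),\qquad p(y)\le e^{-c|y|/\varepsilon-cNy^2}\ \ \text{for }|y|\ge\tfrac12\varepsilon^{1/4},\qquad\Var u\le C\varepsilon^2\,\E(u')^2 .
\end{equation}
The last inequality also holds for $p$ conditioned on a subinterval. The derivatives of $\varphi$ are sums of joint cumulants of $y$ and the variables $N\partial_\theta^jR=\OO(|y|/\varepsilon+y^2/\varepsilon^2)$. Hence
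\begin{equation}\label{derivs}
\partial_\theta^j\partial_m^l\varphi=\Ot(\varepsilon^l)\qquad(j+l\ge1).
\end{equation}
Since $\cS(u)-\cS(v)=\frac12\av{(u-v)\Lambda(u+v)}$, it follows that an approximation of $\varphi$ which is uniform in $\theta$ gives an approximation of $\cS(\varphi)$ with the same $\Ot$ error.

When $\sigma\equiv0$ we write $M_{\rm w}$ and $M_{\rm s}$ for the neutral wall and soft versions of $M$. We also put
\[
T^\rin=-2\gamma^\rin\sqrt{N\hb}+\beta^\rin k,\qquad T^\rout=-2\gamma^\rout\sqrt{N\hb}+\beta^\rout k .
\]

\begin{lemma}\label{slice}
The following hold uniformly in $\theta$.

{\rm(a)} At a charged wall, $\varphi=-\log(m+N\sigma)-N\hb/(m+N\sigma)^2+\Ot(\varepsilon^2)$.

{\rm(b)} Let $\sigma\equiv0$. For bounded $m$, both $M_{\rm s}$ and $2M_{\rm w}$ equal $(2\pi/N\hb)^{1/2}(1+\Ot(N^{-1/2}))$. For $m<0$ we have $\log(M_{\rm w}/M_{\rm s})=\OO(e^{-cm^2/N})$. For $\sqrt N\log N\le-m_*\le2\sqrt N\log N$,
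\[
\int_{m_*}^0\log\frac{M_{\rm w}}{M_{\rm s}}\,dm=T^\rin+\Ot(N^{-1/2}),\qquad
\int_0^\infty\log(mM_{\rm w})\,dm=T^\rout+\Ot(N^{-1/2}).
\]
Part {\rm(b)} also holds with $y_0=\infty$ and $m_*=-\infty$ if $c\le R''\le C$ on the whole line.
\end{lemma}
\begin{proof}
Interpolate linearly between $R$ and its leading term $R^0$, which is $2\sigma y$ in (a) and $2\hb y^2$ in (b). The second derivative of $\log M$ along the interpolation is $N^2\Var(R-R^0)=\Ot(\varepsilon^2)$. Thus
\[
\log M=\log M^0-N\,\E^0(R-R^0)+\Ot(\varepsilon^2).
\]
The Gaussian or exponential integrals on the right may be extended to $y_0=\infty$ with negligible error. Part (a) follows from \eqref{jet} and the second moment of the exponential law.

For (b), put $t=y(2N\hb)^{1/2}$ and $x=m(2N\hb)^{-1/2}$. Then
\[
M^0_{\rm s}=(2\pi/N\hb)^{1/2}e^{x^2},\qquad M^0_{\rm w}=e^{\Phi(x)}M^0_{\rm s},\qquad mM_{\rm w}^0=\sqrt\pi\,xe^{x^2}\erfc x,
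\]
and $\log M=\log M^0+\frac k3(2N\hb)^{-1/2}\,\E^0t^3+\Ot(\varepsilon^2)$. Integration by parts gives
\[
\E^0_{\rm s}t^3=-\tfrac12x(2x^2+3),\qquad\E^0_{\rm w}t^3=-\tfrac12\big[x(2x^2+3)+(x^2+1)\Phi'(x)\big].
\]
Now integrate in $m$, using \eqref{consts} and $\int\varepsilon^2dm=\Ot(N^{-1/2})$. For $m<0$ the mode of the soft density is at least $c|m|/N$. Uniform convexity then gives the bound on $\log(M_{\rm w}/M_{\rm s})$.
\end{proof}

\subsection{Case: varying weight}
\begin{proposition}\label{norms}
Let $\varphi$ be defined from the outer curve $\Gamma_0$. Suppose that $m=n+1-N$ is in the range above, with $m\le0$ if $\Gamma_0$ is soft. Then, for the weight $e^{-NQ}$ and uniformly in $m$,
\begin{equation}\label{hn}
\log h_n=-N\ell+2m\log c_0+\av\varphi+\tfrac12\partial_m\cS(\varphi)+\Ot(\varepsilon^2).
\end{equation}
If $\Gamma_0$ is soft and $m\le-1$, the growth condition on $Q$ can be weakened to $\liminf_{z\to\infty}(Q-\check Q)>0$.
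\end{proposition}
\begin{proof}
We bound $h_n$, the least squared norm of a monic polynomial of degree $n$, from both sides.

\emph{Normalisation.} Put $\delta=\varepsilon^{1/4}$ and
\[
E(w)=\exp\Big(-\sum_{1\le j\le1/\delta}\varphi_{-j}w^{-j}\Big).
\]
By \eqref{derivs}, the omitted Fourier modes of $\varphi$ and $\Lambda\varphi$ contribute $\Ot(\varepsilon^2)$. Hence for $|y|\le\delta$,
\begin{equation}\label{E}
|E|^{\pm2}=e^{\pm(\av\varphi-\varphi)}\big(1\mp y\Lambda\varphi+\Ot(y^2+\varepsilon^2)\big).
\end{equation}
Also $\log|E|=\Ot(1)$ for all $y\le\delta$. Write $V\circ f=\log|w|^2+2\re g(w)$, where $g$ is holomorphic for $y<y_0$, including at $\infty$, and $2g(\infty)=\ell+2\log c_0$. A monic polynomial $P$ of degree $n$ can be written as
\begin{equation}\label{PH}
P(f(w))f'(w)=c_0^{n+1}w^ne^{N(g(w)-g(\infty))}E(w)H(w),
\end{equation}
with $H$ holomorphic for $y<y_0$ and $H(\infty)=1$. Then
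\[
|P|^2e^{-NQ}dA=e^{-N\ell}c_0^{2m}\,|EH|^2\,2e^{-2my-NR}\,dy\,\frac{d\theta}{2\pi}.
\]
Put $\mathsf h=e^{-N\ell+\av\varphi}c_0^{2m}$ and $\bar y=\E y=-\frac12\partial_m\varphi$. We have $\av{\bar y\Lambda\varphi}=-\frac12\partial_m\cS(\varphi)=\Ot(\varepsilon)$. So it suffices to show that $h_n=\mathsf h\,(1-\av{\bar y\Lambda\varphi}+\Ot(\varepsilon^2))$.

\emph{Lower bound.} Let $\tilde p$ be $p$ conditioned on $J_\delta=J\cap[-\delta,\delta]$. By \eqref{pfacts}, the normalising factor is $1+\OO(\varepsilon^2)$. Put $\Psi(\theta,y)=\int_y^\delta\tilde p$. This function is $1$ at the left end of $J_\delta$ and $0$ at the right end. Since $(\partial_y-i\partial_\theta)H=0$, integration by parts gives
\[
\Big\langle\int_{J_\delta}H\,(\Psi_y-i\Psi_\theta)\,dy\Big\rangle=-H(\infty)=-1 .
\]
As $\Psi$ is real, the Cauchy--Schwarz inequality yields
\begin{equation}\label{CS}
1\le\Big\langle\int_{J_\delta}|EH|^2M\tilde p\,dy\Big\rangle\Big\langle\int_{J_\delta}\frac{\tilde p^2+\Psi_\theta^2}{|E|^2M\tilde p}\,dy\Big\rangle .
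\end{equation}
To estimate $\Psi_\theta$, note that it vanishes at both ends of $J_\delta$. Moreover $\partial_y\Psi_\theta=(a-\E a)\tilde p$, where $a=N\partial_\theta R$ and expectations refer to $\tilde p$. Choose $u$ with $u'=\Psi_\theta/\tilde p$. Then
\[
\E(u')^2=\int u'\Psi_\theta\,dy=-{\rm Cov}(u,a)\le C\varepsilon\big(\E(u')^2\,\Var a\big)^{1/2}.
\]
So $\int\Psi_\theta^2/\tilde p\,dy\le C\varepsilon^2\Var a=\Ot(\varepsilon^2)$. By \eqref{E}, the second factor in \eqref{CS} equals $e^{-\av\varphi}(1+\av{\bar y\Lambda\varphi}+\Ot(\varepsilon^2))$. This is the required lower bound.

\emph{Upper bound.} Define a smooth function $\mathsf P$ on $\C$ by \eqref{PH}, with $H$ a cutoff equal to $1$ for $y\le\delta/2$ and to $0$ for $y\ge\delta$. We extend $\mathsf P$ by zero. By \eqref{pfacts} and \eqref{E},
\[
\|\mathsf P\|^2=\mathsf h\,(1-\av{\bar y\Lambda\varphi}+\Ot(\varepsilon^2)),\qquad\|\bar\partial\mathsf P\|^2\le\mathsf h\,e^{-c\delta/\varepsilon-cN\delta^2}.
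\]
At a soft edge we must also account for the region $y<-\delta$. There $R\ge c\delta^2$, and $\int_{-\infty}^0e^{-2my-R}dy$ is bounded, by the growth condition or because $m\le-1$. Its relative contribution is therefore $\OO(e^{-cN\delta^2})$.

Let $G=2\int\log|\cdot-w|\,d\mu_0(w)$, where $\mu_0$ is a smooth probability density supported in the interior of $S$. The function $\Theta=N\check Q-m^-G$ is subharmonic, and $\dd\Theta\ge cN$ inside $S$. We have $e^{-NQ}\le e^{Cm^-}e^{-\Theta}$ on $\C$, and $e^{-\Theta}\le e^{Cm^-}e^{-NQ}$ on $S$. By (A1) there is a solution of $\bar\partial v=\bar\partial\mathsf P$ in $L^2(e^{-\Theta})$ with
\[
\|v\|^2\le e^{Cm^-}\|\bar\partial\mathsf P\|^2=\mathsf h\,\OO(\varepsilon^4).
\]
Here we used that $N\delta^2=N^{3/4}\gg m^-$ when $m<0$. Near infinity $v$ is holomorphic and $e^{-\Theta}\asymp|z|^{-2(N-m^-)}$, so $v=\OO(z^{n-1})$. Thus $\mathsf P-v$ is a monic polynomial of degree $n$, and the upper bound follows.
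\end{proof}

\subsection{Case: fixed weight}
\begin{lemma}\label{fixed}
Consider the weight $e^{-U}1_\D$ with $U\in C^\infty(\overline\D)$. As $n\to\infty$,
\[
\log h_n=-\av U-\log(n+1)+\frac{\av{\partial_rU}}{2n}+\OO(n^{-2}),
\]
uniformly on bounded subsets of $C^\infty(\overline\D)$. For $|a|>1$ we have $a^{-n}P_n(a)\to\exp\sum_{j\ge1}U_{-j}a^{-j}$.
\end{lemma}
\begin{proof}
Repeat the last proof with exponent $2(n+1)y+U$, with $f(w)=w$, $g=0$ and $\varepsilon=1/n$. The slope is at least $n$, so the estimates hold with no logarithmic factors. We have
\[
\varphi=-U-\log(n+1)+\frac{\partial_rU}{2n}+\OO(n^{-2}),\qquad\bar y=\frac1{2n}+\OO(n^{-2}).
\]
Hence $\av{\bar y\Lambda\varphi}=\OO(n^{-2})$. For $v$ we now take the Cauchy transform of $\bar\partial\mathsf P$. It vanishes at infinity and is uniformly $\OO(e^{-cn\delta})$. This proves the first claim.

The polynomial $q=\mathsf P-v-P_n$ has degree less than $n$, and $\|q\|^2=\|\mathsf P-v\|^2-h_n=\OO(n^{-3})$. Therefore $|q(a)|^2\le C\|q\|^2\sum_{j<n}(j+1)|a|^{2j}={\rm o}(|a|^{2n})$. Since $\mathsf P(a)=a^nE(a)$, the second claim follows.
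\end{proof}

\section{Locality and the gas on the sphere}\label{S4}
Let $K_X(z)$ denote the diagonal of the reproducing kernel of the holomorphic functions in $L^2(X,W\,dA)$. The measure $K_XW\,dA$ is unchanged by conformal maps, and by multiplication of $W$ by $|e^{g}|^2$ with $g$ holomorphic. We call the latter a gauge transformation.

Call $Q$ \emph{closed} if $Q(z)$ and $Q(1/z)+\log|z|^2$ are both smooth on $\C$ with positive Laplacian. The droplet of such a potential is the whole sphere. The entire functions in $L^2(e^{-NQ})$ are the polynomials of degree at most $N-2$. This is why we work with $N-1$ particles.

\begin{lemma}\label{loc}
Let $X$ be $\C$, a disk or a half-plane, and let $Q^\sharp$ be subharmonic on $X$. Suppose that $c'e^{-NQ^\sharp}\le W\le e^{-NQ^\sharp}$ for some $c'>0$. In a local holomorphic coordinate $\zeta$, let $D_r=X\cap\{|\zeta|<r\}$, where $r\ge N^{-1/2}$. Fix $t<1$. Suppose that $\dd Q^\sharp\ge c_1>0$ on $D_r$, and that $W=e^{-NQ^\sharp}$ on $D_r\setminus D_{tr}$. Then for $z\in D_{tr}$,
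\[
(1-Ce^{-c\sqrt N r})\,K_{D_r}(z)\le K_X(z)\le K_{D_r}(z),
\]
where $c,C>0$ depend only on $c_1$ and $t$. If $X=\C$ and $Q^\sharp$ is closed, $D_r$ may be a coordinate disk containing $\infty$.
\end{lemma}
\begin{proof}
The norms and the estimate (A1) are invariant under changes of coordinate and gauge, which takes care of the last statement. The upper bound follows from $K_X(z)=\sup|u(z)|^2/\|u\|^2$.

Let $q$ be the normalised reproducing kernel of $D_r$ at $z$. Fix $t<t_1<t_2<t_3<1$. Let $\psi$ be a smooth radial function that rises from $0$ on $D_{t_1r}$ to $c_2\sqrt Nr$ outside $D_{t_2r}$. We can arrange that $|\bar\partial\psi|^2\le Cc_2^2N$ and $|\dd\psi|\le Cc_2N$. Take $c_2$ small, and solve $\bar\partial v=qe^\psi\bar\partial\psi$ on $D_r$ by (A1), with the weight $NQ^\sharp+\psi+\log|\zeta-z|^2$. The logarithmic singularity forces $v(z)=0$. On the support of $\bar\partial\psi$ we have $|\zeta-z|\asymp r$ and $W=e^{-NQ^\sharp}$, so
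\[
\int|v|^2e^{-\psi}W\,dA\le\frac14\int|q|^2e^\psi W\,dA .
\]
The function $(e^\psi-1)q-v$ is holomorphic and vanishes at $z$, so it is orthogonal to $q$. By Cauchy--Schwarz, $\int(e^\psi-1)|q|^2W\,dA\le\frac12\int e^\psi|q|^2W\,dA$. That is, $\int e^\psi|q|^2W\,dA\le2$. So the norm of $q$ outside $D_{t_2r}$ is exponentially small in $\sqrt Nr$.

Let $\omega$ be a cutoff equal to $1$ on $D_{t_2r}$ and to $0$ outside $D_{t_3r}$. Solve $\bar\partial v_1=q\,\bar\partial\omega$ on $X$ with the weight $NQ^\sharp$. Then $\|v_1\|\le Ce^{-c\sqrt Nr}$. The function $u=\omega q-v_1$ is holomorphic on $X$. Both $\|u\|_X$ and $(u,q)_{D_r}$ equal $1+\OO(e^{-c\sqrt Nr})$. Since $u(z)=K_{D_r}(z)^{1/2}(u,q)_{D_r}$, the lower bound follows.
\end{proof}

The bulk density will be compared with
\begin{equation}\label{rhob}
\rho^{\rm b}=Nb+\frac12\dd\log b+\frac1{6N}\dd\big(b^{-1}\dd\log b\big).
\end{equation}

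\begin{corollary}\label{bulk}
Let $X$ be a disk or a half-plane. Let $Q$ be smooth on $\overline X$, with $b\ge c>0$ and with bounded derivatives of $b$. For large real $N$, the density $\rho=K_Xe^{-NQ}$ equals $\rho^{\rm b}+\OO(N^{-2})$ at all points at distance at least $y_N:=N^{-1/2}\log^2N$ from $\partial X$.
\end{corollary}
\begin{proof}
Near the given point, $Nb$ coincides with $\lceil N\rceil b'$, where $b'$ is the density of a closed potential ranging over a bounded family. The two weights are then locally gauge equivalent. Apply Lemma \ref{loc} to both with $r=y_N/2$, and use (A2).
\end{proof}

We extend \eqref{AD} to a domain $G$ containing a neighbourhood of infinity, and to functions $\lambda$ such that $\lambda+4\log|z|$ is smooth at $\infty$, by
\begin{equation}\label{Areg}
A_G(\lambda)=\lim_{r\to\infty}\Big[\int_{G\cap\{|z|<r\}}|\partial\lambda|^2dA+4\av{\lambda(re^{i\theta})}+8\log r\Big]+\frac1\pi\int_{\partial G}\kappa\lambda\,|dz| .
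\end{equation}

\begin{proposition}\label{sphere}
Let $C_0=2\zeta'(-1)+\frac14-\frac12\log2\pi$. For a closed potential,
\[
\log Z_{N-1}[NQ]=-IN^2+N\Big[\ell-\frac12\int b\log\frac{Nb}{2\pi}\,dA\Big]+\frac{A_\C(\log b)}{12}+\frac13\log N+C_0+\OO(N^{-1}).
\]
\end{proposition}
\begin{proof}
For $Q=\log(1+|z|^2)$ we have $h_j=j!(N-2-j)!/(N-1)!$. Also $I=\frac12$, $\ell=0$, $\int b\log b\,dA=-2$ and $A_\C(\log b)=-4$. The formula then follows from (A5).

Join this potential to $Q$ linearly, and denote the derivative along the path by a dot. The derivative of the left side is $-N\int\dot Q\rho\,dA$. Put $\lambda=\log b$. Green's formula gives
\[
\dot I=\int\dot Qb\,dA,\qquad\int\dot b\lambda\,dA=\int\dot Q\,\dd\lambda\,dA+2\dot\ell,\qquad\dot A_\C=-2\int\dot Q\,\dd(b^{-1}\dd\lambda)\,dA,
\]
where $\dot\ell=\dot Q(\infty)$. So the explicit terms on the right have derivative $-N\int\dot Q\rho^{\rm b}dA$. Now apply (A2).
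\end{proof}

\section{Proof of the disk case}\label{S5}
Call $Q\in C^\infty(\overline\D)$ \emph{basic} if $b>0$ and $Q=\log|w|^2+\OO(y^2)$ near the circle. Basic potentials form a convex set which contains $|w|^2-1$. We consider three \emph{disk models}.
\begin{itemize}
\item \emph{Neutral}: $Q$ is basic, and equals $+\infty$ outside $\overline\D$.
\item \emph{Soft}: $Q$ is basic and is smooth across the circle. The function $Q-\log|w|^2$ is lower semicontinuous and positive on $\{|w|>1\}\cup\{\infty\}$.
\item \emph{Charged}: $Q=\tau Q'+2\re g$ on $\overline\D$, and $Q=+\infty$ outside. Here $Q'$ is basic. Further, $g(w)=-\sum_{j\ge1}\sigma_jw^j/j$, where $\sigma_j$ are the Fourier coefficients of a positive real-analytic function $\sigma$ of mean $1-\tau<1$.
\end{itemize}
In the first two cases we put $g=0$ and $\tau=1$. Let $g^*(w)=\overline{g(1/\bar w)}$. Then
\begin{equation}\label{gg}
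2\re(g-g^*)=2(\sigma-\av\sigma)y+\OO(y^3).
\end{equation}
So in each case the function equal to $Q$ in $\overline\D$ and to $\log|w|^2+2\re g^*$ outside is subharmonic, with mass $\sigma\,d\theta/2\pi$ on the circle. It is therefore $\check Q$. Thus $S=\overline\D$, $f_0(w)=w$ and $\ell=0$.

\subsection{Infinitely many particles}
For $U\in C^\infty(\overline\D)$ and the weight $e^{-U}1_\D$, define
\begin{equation}\label{Zinf}
\cZ[U]=\lim_{n\to\infty}\Big(\log Z_n[U]+n\av U+\log n!-\tfrac12\av{\partial_rU}\log n\Big).
\end{equation}
By \eqref{prod} and Lemma \ref{fixed}, the limit exists uniformly on bounded sets. In particular $\cZ$ is continuous. Let $\rho_U=K_\D e^{-U}$ be the density of the full Bergman space.

\begin{lemma}\label{rules}
{\rm(a)} If $g$ is holomorphic near $\overline\D$ and $g(0)=0$, then
\[
\cZ[U+2\re g]-\cZ[U]=\cS(U+2\re g)-\cS(U).
\]

{\rm(b)} If $v\in C^\infty(\overline\D)$ and $v=\OO(y^2)$, then $\cZ[U+v]-\cZ[U]=-\int_0^1\int_\D v\rho_{U+tv}\,dA\,dt$.
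\end{lemma}
\begin{proof}
(a) For $|a|>1$, Christoffel's identity reads
\[
Z_n[U-\log|w-a|^2]=Z_n[U]\,h_n\sum_{j\le n}\frac{|P_j(a)|^2}{h_j}.
\]
Lemma \ref{fixed} and dominated convergence then give
\[
\cZ[U-\log|1-w/a|^2]-\cZ[U]=2\re\sum_{j\ge1}U_{-j}a^{-j}-\log(1-|a|^{-2}).
\]
This is the claim for $e^{-g}=1-w/a$. Iteration proves it whenever $e^{-g}$ is a polynomial. The general case follows by continuity, on approximating $e^{-g}$ by its Taylor polynomials.

(b) The counterterms in \eqref{Zinf} do not depend on $t$. The derivative of $\log Z_n[U+tv]$ is minus the integral of $v$ against the $n$-particle density. That density increases to $\rho_{U+tv}=\OO(y^{-2})$, and dominated convergence applies.
\end{proof}

\begin{proposition}\label{tail}
Let $n$ be the integer with $m_0:=n+1-N\in[0,1)$. Here $N$ is an integer, except that real $N$ is allowed for the potential $|w|^2-1$, with or without a wall. Up to an error $\Ot(N^{-1/2})$, the difference $\log Z_n[NQ]-\cZ[NQ]$ equals
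\begin{align}
&-\av{\log\Gamma(N\sigma)}+\av{\hb/\sigma}+\tfrac12\cS(\log\sigma)&&\text{\rm(charged)},\label{tc}\\
&-\av{T^\rout}+\tfrac{2m_0-1}4\Big\langle\log\frac\pi{2N\hb}\Big\rangle-\tfrac12\log2\pi+\tfrac18\cS(\log\hb)&&\text{\rm(neutral)},\label{tn}\\
&-\av{T^\rin+T^\rout}+\tfrac{2m_0-1}4\Big\langle\log\frac{2\pi}{N\hb}\Big\rangle-\tfrac12\log2\pi+\tfrac18\cS(\log\hb)&&\text{\rm(soft)}.\label{ts}
\end{align}
\end{proposition}
\begin{proof}
\emph{Walls.} Write $\log Z_n=\log Z_{n'}-\sum_{n\le j<n'}\log h_j$, and let $n'\to\infty$ with $N$ fixed. Put $m'=n'+1-N$ and insert \eqref{hn}. The errors sum to $\Ot(N^{-1/2})$. By \eqref{derivs} and (A4), the terms $\frac12\partial_m\cS(\varphi)$ sum to $\frac12[\cS(\varphi)]_{m_0}^{m'}+\Ot(N^{-1/2})$. The value at $m'$ tends to zero, because $\varphi+\log m\to0$. By Lemma \ref{slice}, the value at $m_0$ is $\cS(\log\sigma)$ in the charged case and $\frac14\cS(\log\hb)$ in the neutral case, within the error.

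It remains to sum $\varphi$. Up to $\Ot(N^{-1/2})$ and terms that vanish as $n'\to\infty$, Lemma \ref{slice}, (A4) and Stirling's formula give
\[
\sum_{m=m_0}^{m'-1}\varphi=
\begin{cases}
\log\Gamma(N\sigma)-\log\Gamma(m'+N\sigma)-\hb/\sigma&\text{(charged)},\\[2pt]
T^\rout+(\frac12-m_0)\varphi|_{m=0}+\frac12\log2\pi-\log\Gamma(m')&\text{(neutral)}.
\end{cases}
\]
In both cases $\av{\log\Gamma(m'+N\sigma)}=\log n'!-\tau N\log n'+{\rm o}(1)$. Since $\av Q=0$ and $\frac12\av{\partial_rQ}=\tau$, these are the counterterms in \eqref{Zinf}. This proves \eqref{tc} and \eqref{tn}.

\emph{Soft edge.} We compare with the neutral model obtained by restricting $Q$ to $\overline\D$. Choose an integer $n_*$ such that $m_*=n_*+1-N$ lies in $[-\sqrt N\log N-1,-\sqrt N\log N]$. We claim that
\begin{equation}\label{start}
Z^{\rm w}_{n_*}/Z^{\rm s}_{n_*}=1+\OO(e^{-c\log^2N}).
\end{equation}
Let $P$ have degree less than $n_*$ and norm $1$ for the soft weight. The sub-mean value inequality gives $|P|^2\le CNe^{N(-2t+C_1t^2)}$ on the circle $y=t$, for small $t>0$. Apply the maximum principle to $P/w^{n_*-1}$ outside this circle, with $t=|m_*|/(C_1N)$. For $|w|\ge1$ we get
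\[
|P|^2e^{-NQ}\le CNe^{-m_*^2/(C_1N)}|w|^{2m_*-4}.
\]
The same bound holds for the $n_*$-particle density. So the expected number of particles outside $\overline\D$ is $\OO(e^{-c\log^2N})$, which proves \eqref{start}.

Now sum the difference of the two versions of \eqref{hn} over $m_*\le m<m_0$. The $\cS$ terms again telescope. By Lemma \ref{slice}(b), their wall and soft values agree at both ends within the error. The same lemma and (A4) then give
\[
\log(Z_n^{\rm w}/Z_n^{\rm s})=\av{T^\rin}-(m_0-\tfrac12)\log2+\Ot(N^{-1/2}).
\]
Together with \eqref{tn}, this is \eqref{ts}.
\end{proof}

\subsection{Computation of $\cZ$}
\begin{proposition}\label{Zasym}
For a basic potential and large real $N$,
\begin{equation}\label{Zformula}
\begin{aligned}
\cZ[NQ]={}&-\frac{N^2}2\int_\D Qb\,dA-\frac N2\int_\D b\log\frac{Nb}{2\pi}\,dA+\frac{A_\D(\log Nb)}{12}\\
&+\Big\langle T^\rin+T^\rout-\frac k{16}\Big\rangle+\zeta'(-1)+\frac18+\frac{\log2\pi}4+\Ot(N^{-1/2}).
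\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the Ginibre potential.} For $Q_0=|w|^2-1$ on $\C$ we have $h_j=e^Nj!/N^{j+1}$. By (A5),
\[
\log Z_n=\frac{N^2}4-\frac N2\log\frac N{2\pi}-\frac{\log N}{12}+\zeta'(-1)+\frac{m_0-1}2\log\frac{2\pi}N+\OO(N^{-1}).
\]
Here $b=\hb=1$ and $k=2$. Substitution in \eqref{ts} gives \eqref{Zformula} for $Q_0$.

\emph{Step 2: the bulk.} Put $v=Q-Q_0=\OO(y^2)$ and $Q_t=Q_0+tv$. Let $\rho_t=\rho_{NQ_t}$, and denote $t$-derivatives by a dot. By Lemma \ref{rules}(b), we must compute $-N\int_0^1\int v\rho_t\,dA\,dt$. Both $v$ and $\nabla v$ vanish on the circle, and $k=\partial_r\log b+2$. Green's formula therefore gives
\begin{equation}\label{bulkvar}
-N\int_\D v\rho_t^{\rm b}\,dA=\frac d{dt}\big[\text{first line of \eqref{Zformula}}\big]-\frac1{12}\av{k\,\partial_t\log\hb}.
\end{equation}
It remains to prove that
\begin{equation}\label{layer}
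-N\int_0^1\!\!\int_\D v(\rho_t-\rho_t^{\rm b})\,dA\,dt=\Big[\Big\langle T^\rin+T^\rout-\frac k{16}\Big\rangle\Big]_{t=0}^{t=1}+\frac1{12}\int_0^1\av{k\,\partial_t\log\hb}\,dt+\Ot(N^{-1/2}).
\end{equation}
By Corollary \ref{bulk}, the region $y\ge y_N$ contributes $\OO(N^{-1})$ to the left side.

\emph{Step 3: reduction to one dimension.} In the layer $y\le y_N$ we use the coordinate $\zeta=\theta+iy$ and take densities with respect to $dA(\zeta)=2\,dy\,d\theta/2\pi$. The weight is locally gauge equivalent to $e^{-NR_t}$.

Fix $\theta_0$, and for notational ease let $\theta_0=0$. Choose smooth uniformly convex functions $\tilde R_0,\tilde R_1$ on $\mathbb R$, equal to $y^2$ for $|y|\ge y_2-1$, which agree with $R_0(0,\cdot)$ and $R_1(0,\cdot)$ up to $\OO(y^4)$. This can be done with $y_2$ and all bounds uniform in $\theta_0$. Put $\tilde v=\tilde R_1-\tilde R_0$ and $\tilde R_t=\tilde R_0+t\tilde v$. Let $\tilde\rho_t(y)$ be the Bergman density of the upper half-plane with the weight $e^{-N\tilde R_t(y)}$. We claim that
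\begin{equation}\label{compare}
\rho_t(iy_*)=\tilde\rho_t(y_*)\big(1+\Ot(N^{-1})\big)\qquad\text{uniformly for }0<y_*\le y_N .
\end{equation}
Put $a=\partial_\theta\hb/(4\hb)$ at $\theta=0$, and consider the automorphism $\xi(\zeta)=(1+a^2y_*^2)\zeta/(1-a\zeta)$ of the half-plane. It satisfies $\im\xi(iy_*)=y_*$ and $|\xi'(iy_*)|=1$. On the half-disk $|\zeta|<2y_N$ we have $\im\xi=y(1+2a\theta+\OO(y_N^2))$. So \eqref{jet} gives
\[
R_t(\zeta)=\tilde R_t(\im\xi(\zeta))+\OO(y_N^4).
\]
The two weights thus have ratio $1+\Ot(N^{-1})$ on the half-disk, and so do their local kernels. Lemma \ref{loc}, applied to both, proves \eqref{compare}.

In the layer we also have $\rho_t,\tilde\rho_t=\OO(N+y^{-2})$, by the sub-mean value inequality. Moreover $v-\tilde v=\OO(y^4)$ and $\rho_t^{\rm b}-\tilde\rho_t^{\rm b}=\Ot(1)$. Each of the resulting errors in \eqref{layer} is $\Ot(Ny_N^3)=\Ot(N^{-1/2})$. We apply Corollary \ref{bulk} to the half-plane to restore the range $y\ge y_N$. Up to the error, the left side of \eqref{layer} is then the average over $\theta_0$ of
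\begin{equation}\label{oneD}
-N\int_0^1\!\!\int_0^\infty\tilde v\,(\tilde\rho_t-\tilde\rho_t^{\rm b})\,2\,dy\,dt .
\end{equation}

\emph{Step 4: the one-dimensional problem.} Define $M_{\rm w}$ and $M_{\rm s}$ from $\tilde R_t$, with $y_0=\infty$. By the Fourier transform in $\theta$,
$\tilde\rho_t(y)=\int_{\mathbb R}e^{-2my-N\tilde R_t(y)}M_{\rm w}(m)^{-1}dm$. Writing $[\,\cdot\,]$ for the increment from $t=0$ to $t=1$, Fubini's theorem and Lemma \ref{slice}(b) give
\begin{equation}\label{fub}
\begin{aligned}
-N\int_0^1\!\!\int_0^\infty\tilde v\tilde\rho_t\,2\,dy\,dt&=\int_{\mathbb R}[\log M_{\rm w}]\,dm\\
&=[T^\rin+T^\rout]+\int_{-\infty}^0[\log M_{\rm s}]\,dm+\Ot(N^{-1/2}).
\end{aligned}
\end{equation}
Let $B=\frac14\tilde R_t''$ and $\lambda=\log B$, so that $B(0)=\hb$ and $\lambda'(0)=-k$. Parametrise $m=-\frac N2\tilde R_t'(x)$ by the critical point $x\ge0$. Laplace's method gives, uniformly for $x\le y_2$,
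\[
\log M_{\rm s}=N(x\tilde R_t'-\tilde R_t)+\frac12\log\frac{2\pi}{NB}+\frac1N\Big(\frac{5B'^2}{96B^3}-\frac{B''}{32B^2}\Big)+\OO(N^{-2}).
\]
The range $x>y_2$ contributes an exponentially small amount to the last integral in \eqref{fub}. Since $dm=-2NB\,dx$, that integral equals $[\mathcal F]+\OO(N^{-1})$, where
\[
\mathcal F=\int_0^{y_2}\Big(2N^2B(x\tilde R_t'-\tilde R_t)+NB\log\frac{2\pi}{NB}+\frac{\lambda'^2}{24}\Big)dx-\frac k{16}.
\]
Now differentiate in $t$ and integrate by parts, using $\tilde v(0)=\tilde v'(0)=0$ and $\dot B=\frac14\tilde v''$. This gives
\[
\dot{\mathcal F}=-N\int_0^\infty\tilde v\Big(NB+\frac{\lambda''}8+\frac{(\lambda''/B)''}{96N}\Big)2\,dx-\frac{\dot k}{16}+\frac{k\dot\lambda(0)}{12}.
\]
The expression in parentheses is $\tilde\rho_t^{\rm b}$. Substituting in \eqref{fub} and \eqref{oneD} proves \eqref{layer}.
\end{proof}

\subsection{Expansion for the disk models}
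For a potential satisfying Assumptions \ref{ass}, or a disk model, define
\begin{equation}\label{Adef}
\begin{aligned}
\cA_N(Q)={}&-IN^2+N\Big[\ell+\eta-\frac12\int_Sb\log\frac{Nb}{2\pi}\,dA-\int\log(Ns)\,d\nu\Big]+\frac{\cL_S}{12}+\frac\chi6\log N+C_0\\
&+\sum_{i=0}^d\Big(X_i-\frac{\av{k_i}}{16}-\zeta'(-1)-\frac18\Big),
\end{aligned}
\end{equation}
where
\[
X_i=\begin{cases}
\frac14\av{\log N\hb_i}+\frac18\cS(\log\hb_i)&\text{(soft)},\\[2pt]
\frac14\av{\log N\hb_i}+\frac18\cS(\log\hb_i)+\av{T_i^\rin}+\frac12\log2&\text{(neutral)},\\[2pt]
\frac12\av{\log N\sigma_i}+\frac12\cS(\log\sigma_i)+\av{\hb_i/\sigma_i}+\av{T_i^\rin+T_i^\rout}+\frac14\log2\pi&\text{(charged)}.
\end{cases}
\]
For a closed potential we use the same definition with $\chi=2$, $\cL_S=A_\C(\log b)$, and no boundary terms.

\begin{proposition}\label{models}
For closed potentials and for disk models, $\log Z_{N-1}[NQ]=\cA_N(Q)+\Ot(N^{-1/2})$.
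\end{proposition}
\begin{proof}
The closed case is Proposition \ref{sphere}. For the disk models, $\cD_0=0$, $s=\sigma$ and $I=\frac12\int Q\,d\mu$. In the soft and neutral cases, add \eqref{Zformula} to \eqref{ts} or \eqref{tn} with $m_0=0$.

In the charged case, Lemma \ref{rules}(a) gives $\cZ[NQ]=\cZ[\tau NQ']+N^2\cS(2\re g)$. Apply \eqref{Zformula} with parameter $\tau N$, noting that $\tau\dd Q'=b$. Green's formula gives $\int_\D\re g\;b\,dA=0$, and the definition of $g$ gives $\av{\sigma\re g}=-\cS(2\re g)$. Hence $I=\frac12\int\tau Q'b\,dA-\cS(2\re g)$, so the terms of order $N^2$ agree. Adding \eqref{tc} and using Stirling's formula gives the remaining terms.
\end{proof}

\section{Proof of the general case}\label{S6}
We fill the regions $G_i$ with charge to obtain a closed potential. We then show that the effect of each filling, on both $\log Z_{N-1}$ and $\cA_N$, is the same as in a disk model.

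\subsection{Filling and transplanting}
Fix a small $y_1>0$, and let $D_i$ be the image under $f_i$ of $\{y<y_1\}\cup\{\infty\}$. These sets are disjoint disks in the coordinate $\zeta=1/w$. Let $D_i'$ be the part of $D_i$ where $y<y_1/2$.

\emph{The filled potential.} Choose smooth functions $\psi_i$ on the sphere, positive on $D_i'$ and zero elsewhere, with $\psi_i=2-|\zeta|^2$ near $\overline{G_i}$. For small $c>0$, the function $\check Q-c\sum_i\psi_i$ is strictly subharmonic on the whole sphere, and it is smooth off $\partial S$. Mollifying it near $\partial S$ gives a closed potential $Q^\sharp$ with
\[
Q^\sharp\le\check Q\le Q,\qquad Q^\sharp=Q\quad\text{outside }\textstyle\bigcup_iD_i' .
\]
Put $R_i^\sharp=(Q^\sharp-V_i)\circ f_i$.

\emph{The model of $G_i$.} Define $g$ and $g^*$ from $\sigma_i$ as in Section \ref{S5}, and let $\tau=1-\av{\sigma_i}>0$. Since $\sigma_i$ is analytic, $g^*$ is holomorphic on a neighbourhood of $\{y\le3y_1\}\cup\{\infty\}$ if $y_1$ is small. On $\{y\le y_1\}$ put
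\[
Q_i=\log|w|^2+R_i+2\re g^*,\qquad Q_i^\sharp=\log|w|^2+R_i^\sharp+2\re g^* .
\]
By \eqref{jet} and \eqref{gg}, $Q':=(Q_i-2\re g)/\tau$ equals $\log|w|^2+\OO(y^2)$. The same formula defines it for $0\le y\le3y_1$, where it is strictly subharmonic. It exceeds $-4y_1+y_1^2|w|^2$ for $y\le y_1$ and is smaller than this at $y=3y_1$. A regularised maximum of the two functions therefore extends $Q'$ from $\{0\le y\le y_1\}$ to a basic potential. We set $Q_i=Q_i^\sharp=\tau Q'+2\re g$ in the rest of the disk.

Thus $Q_i$ is a disk model of the same type as $\Gamma_i$, and $Q_i^\sharp$ is closed. Their functions $R$ and $R^\sharp$ are $R_i$ and $R_i^\sharp$.

\begin{proposition}\label{glue}
We have
\[
\log\frac{Z_{N-1}[NQ^\sharp]}{Z_{N-1}[NQ]}=\sum_{i=0}^d\log\frac{Z_{N-1}[NQ_i^\sharp]}{Z_{N-1}[NQ_i]}+\OO(e^{-c\sqrt N}).
\]
\end{proposition}
\begin{proof}
Let $W_t=(1-t)e^{-NQ^\sharp}+te^{-NQ}$. For $t<1$, the entire functions in $L^2(W_t)$ are the polynomials of degree at most $N-2$. Differentiating in $t$ shows that the left side equals
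\[
\sum_i\int_0^1\!\!\int_{D_i'}\big(e^{-NQ^\sharp}-e^{-NQ}\big)K_{\C,t}\,dA\,dt .
\]
The integrand is nonnegative. By Lemma \ref{loc}, we may replace $K_{\C,t}$ by $K_{D_i,t}$ with relative error $\OO(e^{-c\sqrt N})$, uniformly in $t$. Call the resulting integrals $H_i$. The left side is $\OO(N^2)$, by Proposition \ref{sphere} and by restricting the integral $Z_{N-1}[NQ]$ to a disk inside $S$. So it equals $\sum_iH_i+\OO(N^2e^{-c\sqrt N})$.

In the coordinate $w$, a gauge transformation turns the two weights on $D_i$ into $|w|^{-2N}e^{-NR_i}$ and $|w|^{-2N}e^{-NR_i^\sharp}$. They act on the functions that are holomorphic for $y<y_1$ and $\OO(w^{N-2})$ at infinity. For $i\ge1$, the order at infinity comes from the factor $w^N$ in the gauge and from $f_i'=\OO(w^{-2})$. Hence $H_i$ depends only on $R_i$ and $R_i^\sharp$. The same argument applied to the pair $Q_i,Q_i^\sharp$ produces the same number $H_i$, which proves the claim.
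\end{proof}

\begin{lemma}\label{Aglue}
We have $\cA_N(Q)-\cA_N(Q^\sharp)=\sum_{i=0}^d\big(\cA_N(Q_i)-\cA_N(Q_i^\sharp)\big)$.
\end{lemma}
\begin{proof}
We write each term of the left side as a sum over $i$ of quantities determined by $R_i$ and $R_i^\sharp$. The same formulas apply to the models, so this suffices. The claim is clear for the boundary terms in \eqref{Adef}, and for $\eta$ and $\chi-2$.

Let $\phi=\check Q-Q^\sharp$ and $\lambda^\sharp=\log b^\sharp$. The function $\phi$ vanishes outside $\bigcup_iD_i'$, and $\mu-\mu^\sharp=\dd\phi\,dA$. Also $\phi(\infty)=\ell-\ell^\sharp$. From $I=\frac12\int\check Q\,d\mu+\frac12\ell$ and the symmetry of the logarithmic kernel,
\[
I-I^\sharp=\frac12\int\phi\,d(\mu+\mu^\sharp).
\]
Green's formula gives $\int\lambda^\sharp\,d(\mu-\mu^\sharp)=\int\phi\,\dd\lambda^\sharp\,dA+2\phi(\infty)$. So the quantity $\ell-\frac12\int_Sb\log b\,dA-\int\log s\,d\nu$ exceeds its value for $Q^\sharp$ by
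\[
-\frac12\int_Sb\log\frac b{b^\sharp}\,dA-\frac12\int\log\frac{s^2}{b^\sharp}\,d\nu-\frac12\int\phi\,\dd\lambda^\sharp\,dA .
\]
All these integrals are supported in $\bigcup_iD_i$ and are independent of the holomorphic coordinate.

It remains to treat $\cL_S$. Let $\lambda_i^\sharp=\lambda^\sharp\circ F_i+\log|F_i'|^2$ be the logarithm of the density of $\mu^\sharp$ in the coordinate $\zeta$. We claim that
\begin{equation}\label{cocycle}
A_\D(\lambda_i^\sharp)=A_{G_i}(\lambda^\sharp)+\cD_i .
\end{equation}
For $i\ge1$, put $u=\log|F_i'|^2$ and expand the square in \eqref{AD}. By Green's formula the cross term is $\av{(\lambda^\sharp\circ F_i)\,\partial_ru}$. Since $(2+\partial_ru)\,d\theta=2\kappa\,|dz|$ on $\partial G_i$, and $A_\D(u)=\cD_i$, we get \eqref{cocycle}.

For $i=0$, put $u=\log|f_0'|^2$. The same computation in \eqref{Areg} gives
\[
A_{\{|w|>1\}}(\lambda^\sharp\circ f_0+u)=A_{G_0}(\lambda^\sharp)+\int_{|w|>1}|\partial u|^2dA+4u(\infty)-8\log c_0-2\av u .
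\]
The term $-8\log c_0$ comes from the change of the cutoff radius. As $u(\infty)=\av u=2\log c_0$, the right side is $A_{G_0}(\lambda^\sharp)+\cD_0$. The left side is $A_{\{|w|>1\}}(\lambda_0^\sharp(1/w)-4\log|w|)$. Expanding the square, whose cross term is $4\av{\lambda_0^\sharp}-4\lambda_0^\sharp(0)$, shows that it equals $A_\D(\lambda_0^\sharp)$. This proves \eqref{cocycle}.

The curvature terms of $S$ and of the $G_i$ cancel, so $A_\C=A_S+\sum_iA_{G_i}$. With $v=\log(b/b^\sharp)$, \eqref{cocycle} and Green's formula give
\[
\cL_S-A_\C(\lambda^\sharp)=\int_S\big(|\partial v|^2-2v\,\dd\lambda^\sharp\big)dA+\frac1{2\pi}\int_{\partial S}v\,(\partial_n\lambda^\sharp+2\kappa)\,|dz|-\sum_iA_\D(\lambda_i^\sharp).
\]
The function $v$ is supported in $\bigcup_iD_i$. The form $(\partial_n\lambda^\sharp+2\kappa)|dz|$ is twice the geodesic curvature form of the metric $b^\sharp|dz|^2$, so it does not depend on the coordinate. Every term is therefore of the required kind.
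\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{models} and \ref{glue} and Lemma \ref{Aglue} give
\[
\log Z_{N-1}[NQ]=\cA_N(Q)+\Ot(N^{-1/2}).
\]
By \eqref{prod}, it remains to add $\log h_{N-1}$. Proposition \ref{norms} with $m=0$ and Lemma \ref{slice} give
\[
\log h_{N-1}=-N\ell+\Ot(N^{-1/2})+\begin{cases}
\frac12\av{\log(2\pi/N\hb_0)}&(\Gamma_0\text{ soft}),\\[2pt]
\frac12\av{\log(2\pi/N\hb_0)}-\log2&(\Gamma_0\text{ neutral}),\\[2pt]
-\av{\log N\sigma_0}&(\Gamma_0\text{ charged}).
\end{cases}
\]
Together with the term $-\frac12\log2\pi$ of $C_0$, this reverses the signs in $X_0$ that are marked by $e_i$ in the table of the $Y_i$. Since $\sum_ie_i=-\chi$, the coefficient of $\log N$ is
\[
\frac\chi6+\frac14\sum_ie_i+\frac14\sum_{\rm charged}e_i=-\frac\chi{12}+\frac14\sum_{\rm charged}e_i .
\]
Finally, $\av{\hb_i^{1/2}}=\frac1{2\pi}\int_{\Gamma_i}\sqrt b\,|dz|$ and $\sum_i\av{k_i}=2\chi+\frac1{2\pi}\int_{\partial S}\partial_n\log b\,|dz|$. Collecting terms gives \eqref{mainformula}.
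\end{proof}

\appendix
\section{Appendix}
We record the standard results used above.

\medskip\noindent\textbf{(A1) H\"ormander's estimate} \cite{Hor,Ber}. Let $\Theta$ be subharmonic on an open set $X\subset\C$. Suppose that $\dd\Theta\ge c>0$ on an open subset outside which $u$ vanishes. Then $\bar\partial v=u$ has a solution with $\int_X|v|^2e^{-\Theta}dA\le c^{-1}\int_X|u|^2e^{-\Theta}dA$.

\medskip\noindent\textbf{(A2) Bergman kernel expansion} \cite{Lu,MM}, \cite[App.~B]{KMMW}. Let $Q$ be closed and let $N$ be an integer. Then $K_\C e^{-NQ}=\rho^{\rm b}+b\,\OO(N^{-2})$, with $\rho^{\rm b}$ as in \eqref{rhob}. The error is uniform on the sphere, and over families of potentials that are bounded in $C^\infty$ and have uniformly positive curvature. This is the three-term expansion for the $N$th power of a positive line bundle twisted by the canonical bundle.

\medskip\noindent\textbf{(A3) Poincar\'e inequalities.} Consider a probability density proportional to $e^{-V}$ on an interval. If $V''\ge c>0$, then $\Var u\le c^{-1}\E(u')^2$ \cite{BL}. If $V'\ge c>0$, then $\Var u\le4c^{-2}\E(u')^2$. The second inequality follows by integrating $(u-u_0)^2V'e^{-V}$ by parts, where $u_0$ is the value of $u$ at the left endpoint.

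\medskip\noindent\textbf{(A4) Euler--Maclaurin formula.} If $q-p$ is a positive integer, then
\[
\sum_{m=p}^{q-1}u(m)=\int_p^qu+\frac{u(p)-u(q)}2+\OO\Big(\int_p^q|u''|\Big),\qquad
\sum_{m=p}^{q-1}u'(m)=u(q)-u(p)+\OO\Big(\int_p^q|u''|\Big).
\]

\medskip\noindent\textbf{(A5) Stirling and Barnes expansions} \cite[\S5.11, \S5.17]{DLMF}.
\begin{align*}
\log\Gamma(x)&=(x-\tfrac12)\log x-x+\tfrac12\log2\pi+\tfrac1{12x}+\OO(x^{-3}),\\
\log\prod_{j<n}j!&=\frac{n^2}2\log n-\frac{3n^2}4+\frac n2\log2\pi-\frac{\log n}{12}+\zeta'(-1)+\OO(n^{-2}).
\end{align*}

\end{document}
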